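\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Zb}{\mathbb Z}
\newcommand{\Rb}{\mathbb R}
\newcommand{\Tb}{\mathbb T}
\newcommand{\Eb}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\out}{\operatorname{out}}

\begin{document}

\title[Lopsided actions without orderability]{Bernoullicity of Lopsided Principal Algebraic Actions without Orderability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the principal algebraic action of a countably infinite group associated to a lopsided element is Bernoulli, apart from one explicit family in which a central involution acts trivially. In the presence of an order, we show that the homoclinic map is an isomorphism for column lopsided matrices and for semi-lopsided elements with a square-summable inverse. The latter range is optimal for linear elements over free groups.
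\end{abstract}

\maketitle

\section{Introduction}

By Pontryagin duality, a countable module over the integral group ring $\Zb\Gamma$ of a countably infinite group $\Gamma$ gives an action of $\Gamma$ by automorphisms of a compact abelian group. Such an \emph{algebraic action} preserves Haar measure, and one would like to know when it is Bernoulli. For $\Zb$ ergodicity suffices \cite{Lind,MT}, and for $\Zb^d$ completely positive entropy suffices \cite{RS}. These results rest on Ornstein theory, which extends to amenable groups \cite{OW} but not beyond them: there are algebraic factors of Bernoulli shifts which are not Bernoulli \cite{Popa}.

We consider the principal actions $\Gamma\curvearrowright X_f$ for $f\in M_n(\Zb\Gamma)$ (Section~\ref{S-algebraic}). An element $f\in\Zb\Gamma$ is \emph{lopsided} if $|f_{s_0}|>\sum_{s\ne s_0}|f_s|$ for some $s_0\in\Gamma$. Lind and Schmidt \cite{LS} proved Bernoullicity for certain elements $M-a-b$ over indicable groups, by showing that the homoclinic map $\phi_f$ is an isomorphism. Hayes \cite{Hayes} showed that $\phi_f$ is a factor map from a Bernoulli shift whenever $s_0$ is the least element of the support of $f$ in an invariant partial order. Li and Liu \cite{LiLiu} proved that it is then an isomorphism, and extended this to positively row lopsided matrices.

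The order is essential to all three arguments. It excludes $5-a-a^{-1}-b-b^{-1}$ over every group, and over a torsion group it excludes every $f$ with more than one term. Lind and Schmidt ask whether every lopsided element gives a Bernoulli action \cite[Section 8]{LS}. We answer this completely. Call $f$ \emph{exceptional} if $f=\pm(M+(M-1)a)s$, where $M\ge2$, $s\in\Gamma$, and $a$ is a central element of order two.

\begin{theorem}\label{T-main}
Let $\Gamma$ be a countably infinite group and let $f\in\Zb\Gamma$ be lopsided. If $f$ is not exceptional, then $\Gamma\curvearrowright X_f$ is isomorphic to a Bernoulli shift whose base has finite entropy. If $f$ is exceptional, then the action is not Bernoulli.
\end{theorem}

In particular, every lopsided principal action of a torsion-free group is Bernoulli.

The isomorphism in Theorem~\ref{T-main} is not explicit, so it is still of interest to know when $\phi_f$ is an isomorphism. Call $f=\diag(M_1s_1,\dots,M_ns_n)-g$ \emph{one-sided} if the $M_k$ are nonzero integers, $s_k\in\Gamma$, and some semigroup $P\subseteq\Gamma\setminus\{e\}$ contains all the sets $\supp(g^{(km)})s_m^{-1}$. Put
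\[
S_f=\prod_{k=1}^n\{0,\dots,|M_k|-1\},\qquad Q_f=\big(\|g^{(km)}\|_1/|M_k|\big)_{k,m}.
\]

\begin{theorem}\label{T-matrix}
Let $f\in M_n(\Zb\Gamma)$ be one-sided, and suppose that $Q_f$ has spectral radius less than $1$. Let $\nu$ be a probability measure on $S_f$ whose $n$ marginals are uniform. Then $\nu^\Gamma$-almost every $y$ is the only preimage of $\phi_f(y)$ in $S_f^\Gamma$. If $\nu$ is uniform, then $\phi_f$ is an almost topological conjugacy from $(S_f^\Gamma,\nu^\Gamma)$ to $X_f$.
\end{theorem}

The main theorem of \cite{LiLiu} is the case $|M_k|>\sum_m\|g^{(km)}\|_1$ for all $k$. Theorem~\ref{T-matrix} also covers the column lopsided case $|M_k|>\sum_m\|g^{(mk)}\|_1$, which is left open there.

For $n=1$ we can reach the boundary. Let $f=M-g\in\Zb\Gamma$ with $M\ge1$ and $\supp(g)\subseteq P$, and suppose that $fw=1$ for some $w\in\ell^2_\Rb(\Gamma)$. Give $S_f^\Gamma$ the uniform product measure and put $\kappa=(M-1)/2$. Following Hayes, define $\phi_f^\circ(y)=(y-\kappa)w^*\bmod 1$, each coordinate converging in $L^2$. This map takes values in the coset $X_f^\circ=\{x:xf^*\equiv-\kappa\}$ of $X_f$, which we equip with its $X_f$-invariant probability measure.

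\begin{theorem}\label{T-critical}
\begin{enumerate}
\item If $\|g\|_1\le M$, then $\phi_f^\circ:S_f^\Gamma\to X_f^\circ$ is an isomorphism.
\item Let $\Gamma$ be free on $a_1,\dots,a_d$, let $g=\sum g_ia_i$ with $\sum g_i^2<M^2$, and let $w=\sum_{j\ge0}g^j/M^{j+1}$. If $\|g\|_1>M$, then $\phi_f^\circ$ is not injective on any conull set.
\end{enumerate}
\end{theorem}

For odd $M$ we have $X_f^\circ=X_f$, and (1) is the injectivity conjectured by Hayes for semi-lopsided elements \cite[Conjecture 1]{Hayes}. If $\sum_sf_s\ne0$, translation by a constant point identifies $X_f^\circ$ with $X_f$. In the remaining case, which includes the element $2-a-b$ asked about in \cite[Section 8]{LS}, our conclusion concerns the coset only.

Li and Liu also ask whether $X_f$ is Bernoulli whenever $\Gamma$ is torsion-free and $f$ is invertible in $\ell^1_\Rb(\Gamma)$. Our last result answers this for amenable groups.

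\begin{theorem}\label{T-split}
Let $f\in M_n(\Zb\Gamma)$ satisfy $fw=I$ for some $w\in M_n(\ell^2_\Rb(\Gamma))$.
\begin{enumerate}
\item $X_f\times(\Tb^n)^\Gamma\cong(\Tb^n)^\Gamma$. In particular, $X_f$ is a factor of a Bernoulli shift.
\item If $\Gamma$ is amenable, and either $\Gamma$ is torsion-free or the action is faithful, then $X_f$ is Bernoulli.
\item If $n=1$ and $f$ is invertible in $\ell^1_\Rb(\Gamma)$, then $X_f\times X_h$ is a Bernoulli shift with finite base entropy for some $h\in\Zb\Gamma$.
\end{enumerate}
\end{theorem}

We do not settle their question when $\Gamma$ is nonamenable and $f$ is not lopsided.

To prove Theorem~\ref{T-main} we code $X_f$ by a random forest with signed arrows. We then convert the forest into independent variables, one sparse layer at a time. Each layer requires a small auxiliary Bernoulli factor, which is returned afterwards, and the first such factor is split off from the forest itself. The coding is modeled on rotor-routing \cite{HLMPPW} and on the geometric bijections of \cite{BBY}. The sampling of layers is modeled on Wilson's algorithm \cite{Wilson}. The idea of running Ornstein theory along a transformation in the full group of a free factor comes from Bowen \cite{Bowen} and Seward \cite{Seward}.

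Section~\ref{S-prelim} collects notation and tools. The forests are constructed in Section~\ref{S-forest}, and Theorem~\ref{T-main} is proved in Section~\ref{S-Bernoulli}. Section~\ref{S-homoclinic} contains the proofs of Theorems~\ref{T-matrix} and \ref{T-critical}, and Section~\ref{S-split} that of Theorem~\ref{T-split}.

\section{Preliminaries}\label{S-prelim}

Throughout, $\Gamma$ is a countably infinite group with identity $e$. We write $[M]=\{1,\dots,M\}$ and $\Tb=\Rb/\Zb$, and $\pi$ denotes reduction modulo $1$. Actions preserve a probability measure, and null sets are ignored.

\subsection{Algebraic actions}\label{S-algebraic}
We use the conventions of \cite{LiLiu}. Functions on $\Gamma$ are multiplied by convolution, $\Gamma$ acts by the left shift, and $(f^*)^{(km)}_s=f^{(mk)}_{s^{-1}}$. Then
\[
X_f=\{x\in(\Tb^\Gamma)^n:xf^*=0\},
\]
equipped with Haar measure. If $f$ is invertible over $\ell^1_\Rb(\Gamma)$, the \emph{homoclinic map} is $\phi_f(y)=\pi(y(f^*)^{-1})$, for bounded integer-valued $y$. It is continuous on uniformly bounded sets. We have $\phi_f(y)=\phi_f(y')$ exactly when $y'-y=cf^*$ with $c$ bounded and integer-valued.

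If $u$ is invertible in $M_n(\Zb\Gamma)$, then $x\mapsto xu^*$ is an isomorphism $X_f\to X_{fu^{-1}}$ intertwining the homoclinic maps \cite[Section 4]{LiLiu}. So we may always assume that the distinguished terms of $f$ are positive multiples of $e$.

\subsection{Free actions}\label{S-free}
We use two theorems of Tucker-Drob \cite{TD}: a faithful mixing action is free, and so is a nontrivial mixing action of a torsion-free group.

Let $\Omega$ be a free action. A Borel injection $\iota:\Omega\to[0,1]$ gives distinct labels $\iota(s^{-1}\omega)$ to the sites $s\in\Gamma$, and hence an equivariant total order on $\Gamma$. A \emph{random set} is an equivariant Borel map $p$ from $\Omega$ to the subsets of $\Gamma$, and its \emph{density} is $\Pb(e\in p)$. For finite $E\subseteq\Gamma$, call $p$ \emph{$E$-separated} if the sets $sE$, $s\in p$, are disjoint. Its density is then at most $1/|E|$. By \cite[Section 4]{KST}, every random set is a finite union of $E$-separated random sets, and there is a maximal $E$-separated random set. The latter has density at least $1/|E|^2$.

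\subsection{Conditionally independent extensions}
Write $B_h$ for a Bernoulli shift with base entropy $h<\infty$. It is unique up to isomorphism \cite{Seward}, so $B_{h+h'}\cong B_h\times B_{h'}$.

\begin{lemma}\label{L-relative}
Let $Y$ be a free ergodic action. Let $Y'$ be generated over $Y$ by an equivariant family $(N_s)_{s\in\Gamma}$ of countably valued variables which are conditionally independent given $Y$. If $h=H(N_e\mid Y)<\infty$, then $Y'\cong Y\times B_h$ over $Y$.
\end{lemma}

\begin{proof}
Suppose first that $N_e$ takes finitely many values, and let $\rho_y$ be its conditional law. The full group of $Y$ contains an ergodic transformation, so by Dye's theorem it contains one, $T$, conjugate to the dyadic odometer \cite[Section 3]{Kechris}. The extension of $(Y,T)$ with fibers $\bigotimes_{j\in\Zb}\rho_{T^jy}$ is conditionally very weak Bernoulli, since its coordinates are conditionally independent. Its relative entropy is $h$. By Thouvenot's relative isomorphism theorem \cite{Thouvenot,Kieffer}, it is isomorphic over $Y$ to the product of $(Y,T)$ with a Bernoulli $\Zb$-shift of entropy $h$. Under $s\mapsto s^{-1}y$, the $T$-orbits partition $\Gamma$ equivariantly into bi-infinite sequences. Apply the isomorphism along each sequence.

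In general, number the values and reveal the events $\{N_s=j\}$ for $j=1,2,\dots$ in turn. Each step is an extension of the kind just treated, and the entropies $h_j$ of the steps sum to $h$. Thus $Y'\cong Y\times\prod_jB_{h_j}\cong Y\times B_h$.
\end{proof}

The lemma also applies to variables attached to an equivariant family of disjoint finite sets: attach each variable to the least site of its set.

\section{Signed forests}\label{S-forest}

In this section and the next, $f\in\Zb\Gamma$ satisfies $f_e=M>\sum_{s\ne e}|f_s|$. If $M=1$ then $X_f$ is a point, so let $M\ge2$. Write
\[
F:=f^*=M-\sum_{i=1}^M\sigma_ia_i,\qquad a_i\in\Gamma\setminus\{e\},\quad\sigma_i\in\{0,\pm1\},\quad\sigma_M=0.
\]
We regard $F$ as a $\Gamma\times\Gamma$ matrix acting on row vectors, and write $F_U$ for its restriction to $U\subseteq\Gamma$.

\subsection{The forest measure}
Let $r\in[M]^U$. If $\sigma_{r_s}\ne0$ and $t=sa_{r_s}\in U$, we say that $s$ \emph{points to} $t$, and put $(A_r)_{s,t}=\sigma_{r_s}$. All other entries of $A_r$ are zero. The \emph{branch} of $s$ is the restriction of $r$ to the sites reached from $s$ by following arrows, including $s$. We call $s$ an \emph{ancestor} of each of these sites. The sign of a cycle is the product of the signs of its arrows.

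For finite $U$, the determinant $\det(I-A_r)$ is $0$ if $r$ has a positive cycle, and is $2^j$ if $r$ has $j$ cycles, all negative. Expanding each row gives $\sum_r\det(I-A_r)=\det F_U$, as in \cite{Forman}. So
\[
\mu_U(r)=\det(I-A_r)/\det F_U
\]
is a probability measure.

A \emph{loop} $\ell=(s;i_1,\dots,i_n)$ has $n\ge1$, all $\sigma_{i_j}\ne0$, and $a_{i_1}\cdots a_{i_n}=e$. It visits $s,sa_{i_1},\dots$, and has mass $m(\ell)=1/(nM^n)$ and sign $\sigma(\ell)=\prod\sigma_{i_j}$. The loops of length $n$ visiting a given site have total mass at most $(1-1/M)^n$. Expanding the logarithm gives $\det F_U=M^{|U|}\exp(-\sum_{\ell\subseteq U}\sigma(\ell)m(\ell))$.

A pattern $\gamma\in[M]^C$ on a finite set $C\subseteq U$ is \emph{closed} if no site of $C$ points into $U\setminus C$. If $r|_C=\gamma$, then $I-A_r$ is block triangular. Hence, given $r|_C=\gamma$, the rest of $r$ has law $\mu_{U\setminus C}$, and
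\begin{equation}\label{E-pattern}
\mu_U(r|_C=\gamma)=\det(I-A_\gamma)\,M^{-|C|}\exp\Big(\sum_{\ell\subseteq U,\ \ell\cap C\ne\emptyset}\sigma(\ell)m(\ell)\Big).
\end{equation}

Let $\cB_s$ be the set of patterns consisting of a self-avoiding path of arrows from $s$ with an arbitrary symbol at its last site. For $\gamma\in\cB_s$ with $|\gamma|$ sites, put
\[
q(\gamma)=2M^{-|\gamma|}\exp\Big(\sum_{\ell\cap\gamma\ne\emptyset}m(\ell)\Big),
\]
where $\ell$ ranges over loops in $\Gamma$. This bounds the probability that the branch of $s$ is $\gamma$, uniformly in $U$. Give each step of a walk along arrows the weight $1/M$. By the loop-erasure formula \cite[Section 9.5]{LL}, the sum of $q(\gamma)/2$ over the last symbol is the total weight of the walks whose loop-erasure is the given path. Therefore
\begin{equation}\label{E-tail}
\sum_{\gamma\in\cB_s,\ |\gamma|>j}q(\gamma)\le2\sum_{n\ge j}(1-1/M)^n.
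\end{equation}

\begin{lemma}\label{L-forest}
For every $U\subseteq\Gamma$, the measures $\mu_W$ converge weakly as the finite set $W$ increases to $U$. The limit $\mu_U$ has finite branches and satisfies \eqref{E-pattern}. Moreover, $\mu:=\mu_\Gamma$ has the following properties.
\begin{enumerate}
\item It is invariant and mixing.
\item The number of ancestors of a site has finite mean, and all components are finite.
\item Let $J\subseteq\Gamma$, and let $D$ be the set covered by the branches of the sites of $J$. Given these branches, the part outside $D$ of the branch of a site $s\notin D$ has the law $P_{s,D}$ of the branch of $s$ under $\mu_{\Gamma\setminus D}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The right side of \eqref{E-pattern} is continuous in $U$ for the product topology, and \eqref{E-tail} gives tightness of the branches. This proves convergence, and shows that $P_{s,D}$ is continuous in $D$ in total variation.

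Every cylinder set is a countable disjoint union of events given by closed patterns. Two closed patterns become independent as they move apart, because the mass of the loops meeting both tends to zero. This gives (1).

By invariance, the expected number of ancestors of $e$ equals the expected size of the branch of $e$. Every component consists of the ancestors of one site. This gives (2).

For finite $J$, (3) passes to the limit from finite volume. For general $J$ it follows from martingale convergence and the continuity of $P_{s,D}$.
\end{proof}

By \eqref{E-pattern}, every closed pattern without cycles has positive probability. We write $X$ for the action on $([M]^\Gamma,\mu)$.

\subsection{Forests and Haar measure}
The goal of this subsection is the following result.

\begin{proposition}\label{P-coding}
If $f$ is not exceptional, then $X_f\cong X\times B_h$ for some $h<\infty$.
\end{proposition}

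Let $U$ be finite or equal to $\Gamma$. Let $\psi_i(z)=\int_0^z1_{(i-1,i)+M\Zb}(u)\,du$ for $z\in\Rb$, and define $\Psi:\Rb^U\to\Rb^U$ by
\[
\Psi(z)_t=z_t-\sum_i\sigma_i\psi_i(z_{ta_i^{-1}}).
\]
Terms with $ta_i^{-1}\notin U$ are omitted. Then $\Psi$ maps integer points to integer points, and $\Psi(z+Mk)=\Psi(z)+kF_U$ for $k\in\Zb^U$. On the cell $\prod_s[r_s-1,r_s]$, the map $\Psi$ is affine with linear part $I-A_r$.

We shall compare two points $z,z'$ with $\Psi(z)_t=\Psi(z')_t$. Put $\delta=z-z'$ and $\Delta_i(s)=\psi_i(z_s)-\psi_i(z'_s)$. For fixed $s$, the numbers $\Delta_i(s)$ have a common sign and sum to $\delta_s$. Also $\delta_t=\sum_i\sigma_i\Delta_i(ta_i^{-1})$. Hence
\begin{equation}\label{E-loss}
L_t:=\sum_{\sigma_i\ne0}\big(|\Delta_i(ta_i^{-1})|-|\Delta_i(t)|\big)
=\sum_{\sigma_i=0}|\Delta_i(t)|+\Big(\sum_{\sigma_i\ne0}|\Delta_i(ta_i^{-1})|-|\delta_t|\Big)\ge0.
\end{equation}
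If $L_t=0$, then $\Delta_i(t)=0$ whenever $\sigma_i=0$, and no two of the terms $\sigma_i\Delta_i(ta_i^{-1})$ have opposite signs. In particular,
\begin{equation}\label{E-rigid}
L_t=0\ \text{ and }\ \{z_t,z'_t\}\cap\big((M-1,M)+M\Zb\big)\ne\emptyset\quad\Longrightarrow\quad z_t=z'_t.
\end{equation}

Fix an irrational $\alpha$, which we also regard as a constant vector. A \emph{decorated forest} on $U$ is a pair $(r,\zeta)$, where $r$ has finite components and no positive cycle, and $\zeta\in\Tb^U$ solves $\zeta(I-A_r)=\pi(\alpha)$. There are two solutions on a component with a cycle, and one on any other component. Let $\hat\mu_U$ be obtained from $\mu_U$ by choosing the solutions uniformly and independently. For finite $U$ this is the uniform measure on decorated forests. Put $\hat\mu=\hat\mu_\Gamma$.

Let $\cE\subseteq[0,1]^\Gamma$ be the set of vectors whose coordinates are linearly independent over $\mathbb Q$. Given $\eta\in\cE$ and a decorated forest, put $\xi=\eta(I-A_r)^{-1}$. Each $\xi_t$ is a nontrivial rational combination of the $\eta_s$, with $s$ an ancestor of $t$ and coefficients of modulus at most $1$. Thus $\xi_t\ne0$, and $\xi_t$ is integrable. There is a unique $z\in\Rb^U$ with $\pi(z)=\zeta$ such that, for each $t$,
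\[
z_t+\varepsilon\xi_t\in(r_t-1,r_t)\quad\text{for all small }\varepsilon>0.
\]
Then $y=\Psi(z)-\alpha$ is integer-valued and uniformly bounded. For each $t$ we have
\begin{equation}\label{E-perturb}
\Psi(z+\varepsilon\xi)_t=y_t+\alpha+\varepsilon\eta_t\quad\text{for all small }\varepsilon\ge0.
\end{equation}
For $U=\Gamma$, put $\Phi_\eta(r,\zeta)=\phi_f(y)$.

The vector $\eta$ only breaks ties. We shall choose it as a function of the set
\[
Z=\{t:r_t=M,\ \zeta_t\ne0\}=\{t:z_t\in(M-1,M)\}.
\]
If $r_t=M$, then $\zeta_t$ is $\pi(\alpha)$ times the signed number of ancestors of $t$. So $Z$ depends on $r$ alone.

\begin{lemma}\label{L-law}
Under $\hat\mu$, the law of $(Z,\Phi_\eta)$ does not depend on $\eta\in\cE$, and the law of $\Phi_\eta$ is Haar measure on $X_f$.
\end{lemma}

\begin{proof}
Let $W$ be finite. On $\Rb^W$, the map $\Psi$ is at bounded distance from $z\mapsto zF_W/M$, so it is proper of degree one. Its Jacobian is nonnegative. The images of the cell boundaries and of the degenerate cells lie in a locally finite union of hyperplanes with rational normals. For $y\in\Zb^W$ and small $\varepsilon>0$, the point $y+\alpha+\varepsilon\eta$ avoids these hyperplanes. It therefore has exactly one preimage, which lies in a cell independent of $\varepsilon$. Comparing with \eqref{E-perturb}, we see that $(r,\zeta)\mapsto y$ is a bijection from the decorated forests on $W$ onto $\Zb^W/\Zb^WF_W$.

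Suppose that two decorated forests give the same class, with possibly different vectors $\eta$. After adding a vector in $M\Zb^W$ to $z'$, we have $\Psi(z)=\Psi(z')$. The first expression in \eqref{E-loss} gives $\sum_tL_t\le0$, so all $L_t$ vanish. By \eqref{E-rigid}, the two forests have the same $Z$. Thus the law of $(Z,\pi(yF_W^{-1}))$ under $\hat\mu_W$ is independent of $\eta$. Its second marginal is uniform on the finite group $X_W=\pi(\Zb^WF_W^{-1})$.

Now let $W$ increase to $\Gamma$ along a sequence. Each $y_t$, and the event $t\in Z$, is determined by finitely many components, which are $\mu$-almost surely finite. By the Neumann series, the columns of $F_W^{-1}$ converge in $\ell^1$ to those of $F^{-1}$. So these laws converge to the law of $(Z,\Phi_\eta)$.

A character, given by a finitely supported integer column vector $h$, is trivial on $X_W$ exactly when $F_W^{-1}h$ is integral. If this happens infinitely often, then $F^{-1}h$ is integral and summable, hence finitely supported, and $h$ is trivial on $X_f$. So every nontrivial character of $X_f$ has mean zero under the law of $\Phi_\eta$.
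\end{proof}

\begin{lemma}\label{L-free}
If $f$ is not exceptional, then the factor of $X$ generated by $Z$ is free.
\end{lemma}

\begin{proof}
The factor is mixing, so it suffices to show that it is faithful. Suppose that $b\ne e$ acts trivially, and let $i<M$. Consider the closed pattern with $r_b=i$, and with symbol $M$ at $e$, at $ba_i$, and at all other sites that could point to $e$ or $b$. It has positive probability, and it gives $b\notin Z$. Hence it must give $e\notin Z$. This forces $ba_i=e$ and $\sigma_i=-1$.

As $i$ was arbitrary, $F=M+(M-1)b^{-1}$. This determines $b$, so the kernel of the action is $\{e,b\}$. Thus $b$ is a central involution and $f$ is exceptional.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P-coding}]
Choose a Borel injection $\iota$ from the subsets of $\Gamma$ into a Cantor subset of $[0,1]$ that is linearly independent over $\mathbb Q$. By Lemma~\ref{L-free}, $\eta(Z)=(\iota(s^{-1}Z))_{s\in\Gamma}$ lies in $\cE$ almost surely. The map $\Phi=\Phi_{\eta(Z)}$ is equivariant.

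By Lemma~\ref{L-law}, for almost every $Z$ the conditional law of $\Phi_\eta$ given $Z$ is the same for all $\eta$ in a fixed countable dense subset of $\cE$. For each decorated forest, $\Phi_\eta$ is continuous in $\eta\in\cE$. So the conditional law is the same for all $\eta\in\cE$, and $\Phi$ sends $\hat\mu$ to Haar measure.

To prove injectivity, take two decorated forests that are conditionally independent given $\Phi$. Their joint law is invariant. We have $y-y'=kF$ with $k$ bounded and integral. After replacing $z'$ by $z'+Mk$, we get $\Psi(z)=\Psi(z')$. By invariance, the first expression in \eqref{E-loss} has mean zero, so $L_t=0$ almost surely. By \eqref{E-rigid} we have $Z=Z'$, and hence both forests use the same $\eta$.

By \eqref{E-perturb}, we may now apply \eqref{E-loss} to $z+\varepsilon\xi$ and $z'+\varepsilon\xi'$. For small $\varepsilon\ge0$, each $|\Delta_i(s)|$ is affine in $\varepsilon$, with slope bounded in modulus by the integrable variable $|\xi_s|+|\xi'_s|$. Thus the slope of $L_t$ is nonnegative and has mean zero. It follows that, for each $t$, $L_t=0$ for all small $\varepsilon$.

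Suppose that $\delta_s\ne0$ for small $\varepsilon>0$. Since $z_s+\varepsilon\xi_s$ lies in the open interval $(r_s-1,r_s)$, we have $\Delta_{r_s}(s)\ne0$. As $L_s=0$, the site $s$ points to some $t$. As $L_t=0$, the number $\delta_t$ is nonzero and has the sign of $\sigma_{r_s}\delta_s$. Continuing along the finite branch of $s$, we find that it ends in a positive cycle, which is impossible. So $z=z'$ and $\xi=\xi'$, and the decorated forests coincide.

Thus $\Phi$ is an isomorphism. Finally, $X$ is free by Lemma~\ref{L-free}, and the decorations are conditionally independent over the cycles. Apply Lemma~\ref{L-relative}.
\end{proof}

\section{Bernoullicity}\label{S-Bernoulli}

In this section we show that $X$ is Bernoulli. Let $\Omega$ be a nontrivial Bernoulli shift, independent of $X$. All random sets below are functions of $\Omega$. For a random set $J$, let $Y_J$ be the factor of $\Omega\times X$ generated by $\Omega$ and the branches of the sites in $J$. It is free and ergodic. The key fact is that a sparse layer of branches can be removed with little auxiliary entropy.

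\begin{lemma}\label{L-layer}
There are a finite set $E_0\subseteq\Gamma$ and a constant $H<\infty$ with the following property. If $J,p$ are random sets and $p$ is $E_0$-separated of density $\tau$, then
\[
Y_{J\cup p}\times B_a\cong Y_J\times B_{\tau H}\quad\text{for some }0\le a\le\tau H.
\]
\end{lemma}

We first deduce Theorem~\ref{T-main}.

\begin{corollary}\label{C-peel}
For every random set $J$ and every $b>0$, the action $Y_J\times B_b$ is Bernoulli with finite base entropy, provided that $\Omega$ has finite base entropy.
\end{corollary}

\begin{proof}
Choose a finite $E\supseteq E_0$ with $H/|E|\le b$. Write $J$ as a union of $E$-separated random sets $p_1,\dots,p_l$, and put $J_j=p_1\cup\dots\cup p_j$. For $b'\ge b$, Lemma~\ref{L-layer} gives $Y_{J_j}\times B_{b'}\cong Y_{J_{j-1}}\times B_{b''}$ with $b'\le b''<\infty$. After $l$ steps we reach $Y_\emptyset=\Omega$.
\end{proof}

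\begin{proposition}\label{P-forest}
The action $X$ is Bernoulli with finite base entropy.
\end{proposition}

\begin{proof}
Suppose first that $M\ge3$. Call $s$ \emph{marked} if $r_s\in\{1,2\}$ and $r_{sa_1}=r_{sa_2}=M$. Exchanging the symbols $1$ and $2$ at a marked site changes neither the marked set nor the cycles. It therefore preserves $\mu$, as one sees in finite volume.

Let $X'$ be the factor that forgets which of the two symbols occurs at each marked site. It is mixing. It is also faithful, since it retains $\{s:r_s=M\}$ and, for $s\ne e$, the event $r_e=M$, $r_s=1$ has positive probability. So it is free. Given $X'$, the forgotten symbols are independent and uniform. By Lemma~\ref{L-relative},
\[
X\cong X'\times B_{h_0},\qquad h_0=\Pb(e\text{ is marked})\log2>0.
\]

Call $s$ a \emph{leaf} if no site points to it. Changing the symbol at a leaf does not affect cycles. Fix a finite set $E\supseteq\{e,a_1,\dots,a_M\}$ with $|E|\ge6$, and choose
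\[
0<\varepsilon<\min\big\{h_0/2,\ |E|^{-2}\,\Pb(e\text{ is a leaf})\log M\big\}.
\]
Let $\Omega=B_\varepsilon$, and let $p$ be a maximal $E$-separated random set. Call a marked site $s$ \emph{free} if $s,sa_1,sa_2\notin p$.

No site of $p$ can point to another site of $p$. It follows that exchanging symbols at free marked sites, and changing symbols at leaves in $p$, both preserve the set of free marked sites and the set of leaves in $p$. Let $Y^1$ be the factor of $\Omega\times X$ that forgets the symbols at the free marked sites, let $Y^2$ forget those at the leaves in $p$, and let $Y^{12}$ forget both. Given $Y^{12}$, all the forgotten symbols are independent and uniform. The two families have entropies
\[
h_1=\Pb(e,a_1,a_2\notin p)\,h_0>\varepsilon,\qquad h_2=\Pb(e\in p)\,\Pb(e\text{ is a leaf})\log M>\varepsilon.
\]
Lemma~\ref{L-relative} gives
\[
Y^1\cong\Omega\times X'\times B_{h_0-h_1},\qquad Y^1\cong Y^{12}\times B_{h_2},\qquad Y^2\cong Y^{12}\times B_{h_1}.
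\]
Consequently
\[
X\cong X'\times\Omega\times B_{h_0-\varepsilon}\cong Y^1\times B_{h_1-\varepsilon}\cong Y^{12}\times B_{h_1+h_2-\varepsilon}\cong Y^2\times B_{h_2-\varepsilon}.
\]
The branches of the sites outside $p$ cover everything except the leaves in $p$. So $Y^2=Y_{\Gamma\setminus p}$, and Corollary~\ref{C-peel} applies.

Now let $M=2$. If $\sigma_1=0$ or $a_1$ has infinite order, there are no loops and $\mu$ is the uniform product measure. Otherwise $C=\langle a_1\rangle$ is finite, and the restrictions of $r$ to the cosets $sC$ are independent by \eqref{E-pattern}. Call a coset \emph{empty} if $r=2$ on it. Fix $b\notin C$, and mark a nonempty coset $sC$ if $r=2$ on $sCbC$. Let $X'$ forget the contents of the marked cosets, remembering only that they are nonempty.

This factor is faithful. Indeed, for $s\notin C$ it can happen that $C$ is nonempty and $sC$ is empty. For $s\in C\setminus\{e\}$ it can happen that $r_e=r_b=1$ and $r_s=2$, and then $C$ is unmarked. Thus $X'$ is free, and Lemma~\ref{L-relative} gives $X\cong X'\times\Omega$ with $\Omega=B_{h_0}$ and $h_0>0$. The action $X'\times\Omega$ arises from $\Omega$ by two conditionally independent extensions: first reveal which cosets are empty, then reveal the unmarked nonempty ones. By Lemma~\ref{L-relative} it is Bernoulli.
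\end{proof}

\begin{proof}[Proof of Theorem~\ref{T-main}]
If $f$ is not exceptional, combine Propositions~\ref{P-coding} and \ref{P-forest}. Let $f=M+(M-1)a$ be exceptional. Subtracting the relations at $s$ and $sa$ gives $x_s=x_{sa}$ for all $x\in X_f$. So the central element $a$ acts trivially. But $X_f$ contains the nonzero constant point $1/(2M-1)$, and nontrivial Bernoulli shifts are faithful.
\end{proof}

It remains to prove Lemma~\ref{L-layer}. We begin by sampling all the laws $P_{s,D}$ from a single countable probability space. For $s\in D$, let $P_{s,D}$ be the point mass at the empty pattern.

\begin{lemma}\label{L-tape}
There are a countably valued random variable $T_s$ of finite entropy, a finite set $R_s=R(T_s)$ containing $s$ with $\Eb|R_s|^2<\infty$, and patterns $\out(T_s,D)$ for $D\subseteq\Gamma$, such that $\out(T_s,D)$ has law $P_{s,D}$, is supported in $R_s$, and depends on $D$ only through $D\cap R_s$. The construction is equivariant in $s$.
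\end{lemma}

\begin{proof}
Let $|q|=\sum_{\gamma\in\cB_s}q(\gamma)$. An \emph{attempt} consists of a pattern $\gamma\in\cB_s$ with law $q/|q|$, an independent uniform $j_0\in\{1,2\}$, and a Poisson process of pairs $(\ell,j)$. Here $\ell$ is a loop meeting $\gamma$, $j\in\{1,2\}$, and each pair has intensity $m(\ell)$.

Let $s\notin D$ and $U=\Gamma\setminus D$. We \emph{accept} the attempt for $D$ if all of the following hold:
\begin{itemize}
\item $\gamma$ is a closed pattern in $U$;
\item $j_0\le\det(I-A_\gamma)$;
\item no Poisson point $(\ell,j)$ satisfies $j\le1-\sigma(\ell)1_{\ell\subseteq U}$.
\end{itemize}
For closed $\gamma$, the probability of proposing $\gamma$ and accepting is
\[
\frac{q(\gamma)}{|q|}\cdot\frac{\det(I-A_\gamma)}2\cdot\exp\Big(-\sum_{\ell\cap\gamma\ne\emptyset}\big(1-\sigma(\ell)1_{\ell\subseteq U}\big)m(\ell)\Big)=\frac{P_{s,D}(\gamma)}{|q|},
\]
by \eqref{E-pattern}. So the first accepted pattern in a sequence of independent attempts has law $P_{s,D}$.

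One attempt of positive probability is accepted for every $D\not\ni s$: the single symbol $M$ at $s$, with $j_0=1$ and no loops. Let $T_s$ be the sequence of attempts up to the first occurrence of this one. Let $\out(T_s,D)$ be the first accepted pattern, or the empty pattern if $s\in D$. Let $R_s$ consist of all sites visited by the paths and loops in $T_s$, together with the targets of the last arrows.

By \eqref{E-tail} and the exponential bound on loop masses, the total length of these paths and loops has finite second moment. This bounds $\Eb|R_s|^2$. Moreover, $T_s$ can be written as a word over a fixed finite alphabet, with length at most a constant times this total length. Hence $T_s$ has finite entropy.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L-layer}]
Put $H=H(T_e)$, $k(u,u')=\Pb(u,u'\in R_e)$, and $C=\sum k(u,u')=\Eb|R_e|^2\ge1$. Choose a finite set $E_0$ such that the sum of $k$ outside $E_0\times E_0$ is at most $\beta=1/(16C^2)$.

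\emph{Step 1: finite clusters.} Let $p$ be $E_0$-separated and let the $T_s$, $s\in p$, be independent. Join $s$ and $t$ if $R_s\cap R_t\ne\emptyset$. We claim that all components of this graph are finite.

Consider a path of distinct vertices $s_0,\dots,s_n$ with $s_0$ fixed. Choose $v_i\in R_{s_{i-1}}\cap R_{s_i}$ for $1\le i\le n$, and put $v_0=s_0$ and $v_{n+1}=s_n$. The pairs $(s_i^{-1}v_i,s_i^{-1}v_{i+1})$, $0\le i\le n$, determine the path. By separation, no two consecutive pairs both lie in $E_0\times E_0$. So at least $n/2$ pairs lie outside it. The expected number of such paths is therefore at most $(2C)^{n+1}\beta^{n/2}$. This is finite and tends to zero, which proves the claim.

\emph{Step 2: a common extension.} Order $p$ using $\Omega$. For $s\in p$, let $D_s$ be the set covered by the branches of the sites in $J\cup\{t\in p:t<s\}$. Let $N_s$ be the part of the branch of $s$ outside $D_s$. Each site has finitely many ancestors, so $D_s$ is covered by the branches from $J$ and the patterns $N_t$ with $t<s$. By Lemma~\ref{L-forest}(3), given $Y_J$ and $(N_t)_{t<s}$, the pattern $N_s$ has law $P_{s,D_s}$.

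Extend $Y_{J\cup p}$ by conditionally independent variables $T_s$, $s\in p$. Here $T_s$ has the law of Lemma~\ref{L-tape} conditioned on $\out(T_s,D_s)=N_s$. Call the extension $\widetilde Y$. Conditioning does not increase entropy on average, so Lemma~\ref{L-relative} gives $\widetilde Y\cong Y_{J\cup p}\times B_a$ with $a\le\tau H$.

The conditional law of $T_t$ involves only $N_t$ and $D_t$. So $N_s$ still has law $P_{s,D_s}$ given $Y_J$ and $(N_t,T_t)_{t<s}$. Given the same data, $T_s$ therefore has its unconditioned law. It follows that the $T_s$ are independent given $Y_J$, with the law of Lemma~\ref{L-tape}.

Finally, $N_s=\out(T_s,D_s\cap R_s)$. The set $D_s\cap R_s$ is determined by $Y_J$, $T_s$, and the patterns $N_t$ with $t<s$ adjacent to $s$ in the graph of Step 1. By induction within each finite component, $Y_J$ and the $T_s$ determine all the $N_s$. Thus they generate $\widetilde Y$, and Lemma~\ref{L-relative} gives $\widetilde Y\cong Y_J\times B_{\tau H}$.
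\end{proof}

\section{The homoclinic map}\label{S-homoclinic}

In this section $f=M-g$ is one-sided, with $M=\diag(M_1,\dots,M_n)$, all $M_k>0$, and $g$ supported in $P$. Put $\bar P=P\cup\{e\}$.

The next lemma is a conditional version of the Fourier argument of Hayes \cite{Hayes}, as presented in \cite[Section 5]{LiLiu}. Suppose that $fw=I$ for some $w\in M_n(\ell^2_\Rb(\Gamma))$ supported in $\bar P$. Then $w_e=M^{-1}$. Let $y$ have the uniform product law on $S_f^\Gamma$, and put $x=(y-\kappa)w^*$ and $\theta=\pi(x)$. Here $\kappa$ is the mean of $y_e$; if $w$ is summable, we also allow $\kappa=0$.

\begin{lemma}\label{L-Fourier}
The law of $\theta$ is the $X_f$-invariant probability measure on $\{\theta:\theta f^*\equiv-\kappa\}$. If $UP\subseteq U$, then $\theta|_U$ is a function of $y|_U$, and $y|_U$ is conditionally independent of $\theta$ given $\theta|_U$.
\end{lemma}

\begin{proof}
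The variable $x_s$ depends only on $y|_{s\bar P}$. For $h\in(\Zb\Gamma)^n$, the associated character is
\[
\chi_h(\theta)=\exp\Big(2\pi i\sum_{t,k}(y-\kappa)_{t,k}(hw)_{t,k}\Big).
\]
A nearest integer vector $v$ to $hw$ has finite support. Replacing $h$ by $h-vf$ multiplies $\chi_h(\theta)$ by a constant, so we may assume that $\|hw\|_\infty\le1/2$.

If $h$ is supported in $U$, then $\chi_h(\theta)$ is a function of $\theta|_U$. Otherwise, choose $t\in\supp(h)\setminus U$ outside $t'P$ for all $t'\in\supp(h)\setminus U$. As $UP\subseteq U$, the same holds for all $t'\in\supp(h)$. So $(hw)_t=h_tM^{-1}$, and some coordinate $(hw)_{t,k}$ lies in $M_k^{-1}\Zb\setminus\Zb$. Averaging over $y_{t,k}$ gives $\Eb(\chi_h(\theta)\mid y|_U)=0$.

Thus the law of $\theta$ given $y|_U$ depends only on $\theta|_U$. For $U=\emptyset$ we obtain $\Eb\chi_h(\theta)=0$ for all $h\notin(\Zb\Gamma)^nf$, which identifies the law of $\theta$.
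\end{proof}

\begin{proof}[Proof of Theorem~\ref{T-matrix}]
The series $f^{-1}=\sum_j(M^{-1}g)^jM^{-1}$ converges in $\ell^1$, because the entries of $(M^{-1}g)^j$ have norms bounded by those of $Q_f^j$. There is therefore an integer $N$ such that any $y,y'\in S_f^\Gamma$ with the same image satisfy $y'-y=cf^*$, with $c$ integral and $\|c\|_\infty\le N$. Explicitly,
\[
M_kc_{s,k}=y'_{s,k}-y_{s,k}+\sum_{a,m}g_a^{(km)}c_{sa,m}.
\]
Li and Liu follow the sites where $|c|$ is maximal. We instead bound all values of $c$ at once.

Put $y^+_{s,k}=M_k-1-y_{s,k}$ and $y^-_{s,k}=y_{s,k}$. Define nonnegative integers by $b^{\pm,0}_{s,k}=N$ and
\[
b^{\pm,j+1}_{s,k}=\Big\lfloor\frac1{M_k}\Big(y^\pm_{s,k}+\sum_{a,m}|g_a^{(km)}|\,b_{sa,m}^{\pm\sgn(g_a^{(km)}),\,j}\Big)\Big\rfloor.
\]
By induction, $\pm c_{s,k}\le b^{\pm,j}_{s,k}$ for every such $c$, and $b^{\pm,j}_{s,k}$ depends only on $y|_{s\bar P}$. Hence the inner sum is independent of the uniform variable $y^\pm_{s,k}$. For each integer $l$ we have $\sum_{i=0}^{M_k-1}\lfloor(i+l)/M_k\rfloor=l$. So the vectors $\beta^j=(\Eb(b^{+,j}_{e,k}+b^{-,j}_{e,k}))_k$ satisfy $\beta^{j+1}=Q_f\beta^j$, and they tend to zero. The probability that $y$ admits some $c$ with $c_{s,k}\ne0$ is at most $\beta^j_k$ for every $j$. This proves the first assertion.

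For uniform $\nu$, Lemma~\ref{L-Fourier} shows that $\phi_f$ sends $\nu^\Gamma$ to Haar measure. In particular it is onto. The points of $X_f$ with exactly one preimage form an invariant conull $G_\delta$ set, and so do their preimages. Both sets are residual, since both measures have full support. By compactness, $\phi_f$ restricts to a homeomorphism between them. This is the definition of almost topological conjugacy used in \cite{LiLiu}.
\end{proof}

\begin{lemma}\label{L-inverse}
Let $K\in\Rb\Gamma$ be supported in $P$, with $\|K\|_1\le1$. If $v\in\ell^2_\Rb(\Gamma)$ and $(1-K)v=1$, then $v$ is the Ces\`aro sum in $\ell^2$ of $\sum_{j\ge0}K^j$.
\end{lemma}

\begin{proof}
We have $v=\sum_{j<N}K^j+K^Nv$. By the mean ergodic theorem, the averages of $K^Nv$ converge to some $v'\in\ell^2$ with $Kv'=v'$. If $v'\ne0$, the finite set on which $|v'|$ is maximal is preserved by $a^{-1}$ for each $a\in\supp(K)$. This is impossible, since elements of $P$ have infinite order.
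\end{proof}

\begin{proof}[Proof of Theorem~\ref{T-critical}]
(1). Put $K=g/M$. Let $|K|$ be its coefficientwise modulus, and let $G=\sum_j|K|^j$. By Lemma~\ref{L-inverse}, $w$ is supported in $\bar P$ and $|Mw|\le G$ pointwise. By Lemma~\ref{L-Fourier}, $\phi_f^\circ$ is a factor map onto $X_f^\circ$.

Let $y,y'$ be conditionally independent given their common image $\theta$. We must show that $y=y'$. The process $c=(y'-y)w^*$ is stationary, square-integrable and integer-valued. Put
\[
u_s=\sum_aK_ac_{sa},\qquad d_s=c_s-u_s=(y'_s-y_s)/M,\qquad\bar d_s=|c_s|-|u_s|.
\]
Since $|d_s|<1$ and $c_s$ is an integer, $c_s\ge0$ when $u_s\ge0$, and $c_s\le0$ when $u_s\le0$. Hence $\bar d_s=\sgn(u_s)d_s$ and $\bar d_s^2=d_s^2$.

Suppose that $UP\subseteq U$, $sP\subseteq U$ and $s\notin U$. Let $\cF_U$ be generated by $y|_U$ and $y'|_U$. By Lemma~\ref{L-Fourier}, the law of $y'|_U$ given $y$ depends only on $\theta|_U$, and hence only on $y|_U$. So $y_s$ is independent of $\cF_U$. By symmetry the same holds for $y'_s$. As $u_s$ is $\cF_U$-measurable,
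\[
\Eb(d_s\mid\cF_U)=\Eb(\bar d_s\mid\cF_U)=0.
\]
Two distinct sites can be named so that $s\notin t\bar P$. Taking $U=sP\cup t\bar P$, we see that $(d_s)$ and $(\bar d_s)$ are both orthogonal families of mean zero. They have the same variance $v$. If $v=0$ we are done, so suppose that $v>0$. From $c=d\,(Mw)^*$ we get
\begin{equation}\label{E-variance}
\Eb c_e^2=v\|Mw\|_2^2.
\end{equation}

We have $\Eb|u_s|=\Eb|c_s|$, $|u_s|\le\sum_a|K_a||c_{sa}|$, and $\|K\|_1\le1$. So the first inequality is almost surely an equality, and
\[
|c_s|=\sum_a|K_a||c_{sa}|+\bar d_s.
\]
The function $\varphi(t)=\Eb(|c_e|\bar d_t)$ lies in $\ell^2$ by Bessel's inequality. The last identity gives $(1-|K|)\varphi=v\cdot1$, so $\varphi=vG$ by Lemma~\ref{L-inverse}. Now apply Bessel's inequality to $|c_e|$, using the constant function and the $\bar d_t$:
\[
\Eb c_e^2\ge(\Eb|c_e|)^2+v\|G\|_2^2\ge(\Eb|c_e|)^2+v\|Mw\|_2^2.
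\]
Together with \eqref{E-variance} this gives $c=0$, contradicting $v>0$.

(2). Put $\varrho=\sum g_i^2/M^2<1$. For a symmetric law $\lambda$ on $\Zb$, let $\mathcal T\lambda$ be the law of
\begin{equation}\label{E-recursion}
\Big\lfloor\frac{M-1-y+\sum_ig_ic_i}{M}\Big\rfloor.
\end{equation}
Here the $c_i$ have law $\lambda$, $y$ is uniform on $S_f$, and all are independent. This is the unbiased rounding of $u=\sum g_ic_i/M$ to an adjacent integer. So $\mathcal T\lambda$ is symmetric, its second moment is at most $\varrho\,\Eb c_1^2+1/4$, and its first absolute moment is $\Eb|u|$.

Write $m=\Eb|c_1|$. Jensen's inequality gives $\Eb|u|\ge m/M$. If $m\le1$, the events on which exactly one $c_i$ is nonzero give
\[
\Eb|u|\ge m(1-m)^{d-1}\|g\|_1/M.
\]
Choose $0<\varepsilon<1$ with $(1-\varepsilon)^{d-1}\|g\|_1\ge M$. Then $\mathcal T$ preserves the set of symmetric laws with $m\ge\varepsilon/M$ and second moment at most $1/(1-\varrho)$. This set is nonempty, convex and weakly compact, and $\mathcal T$ is continuous on it. So it contains a fixed point $\lambda$.

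Let $l:\Gamma\to\Zb$ be the homomorphism with $l(a_i)=1$ for all $i$. Let $y$ have the uniform product law. Independently, choose $c_s$ with law $\lambda$, independently for all $s$ with $l(s)\ge N$. Define $c_s$ for $l(s)<N$ by \eqref{E-recursion}, with $y=y_s$ and $c_i=c_{sa_i}$.

Distinct positive words of the same length have disjoint sets of positive extensions. Hence, when $l(s)+j\le N$, the variables $c_{st}$, with $t$ a positive word of length $j$, are independent with law $\lambda$. On $\{l<N\}$, the process $y'=y+cf^*$ takes values in $S_f$ and satisfies $y'_s\equiv y_s-\sum g_ic_{sa_i}\pmod M$. So its coordinates there are independent and uniform.

Let $N\to\infty$ and pass to a weak limit. We obtain $y,y',c$ such that $y$ and $y'$ both have the uniform product law and $y'-y=cf^*$. With $K=g/M$,
\[
(y'-y)\Big(\sum_{i<j}K^i/M\Big)^*=c-c(K^j)^*.
\]
Each coordinate of the last term has second moment $\varrho^j\Eb c_e^2$, which tends to zero. Thus $(y'-y)w^*=c$. So $\phi_f^\circ(y)=\phi_f^\circ(y')$ almost surely, while $y\ne y'$ with positive probability.
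\end{proof}

\section{Splitting}\label{S-split}

\begin{proof}[Proof of Theorem~\ref{T-split}]
(1). Right multiplication by $f$ is injective on $(\Zb\Gamma)^n$, since $fw=I$. By duality, $\theta\mapsto\theta f^*$ is a surjective endomorphism of $(\Tb^n)^\Gamma$, with kernel $X_f$.

For $u\in(\Tb^n)^\Gamma$, let $\tilde u$ be its lift with coordinates in $[-1/2,1/2)$. Under Haar measure these coordinates are independent and centered. So $\Sigma(u)=\pi(\tilde uw^*)$ is defined almost everywhere. It is equivariant, and $\Sigma(u)f^*=u$. Haar measure disintegrates along the cosets of $X_f$, and hence
\[
(x,u)\mapsto x+\Sigma(u)
\]
is an isomorphism from $X_f\times(\Tb^n)^\Gamma$ onto $(\Tb^n)^\Gamma$.

(2). By (1) the action is mixing, so it is trivial or free by Section~\ref{S-free}. A free factor of a Bernoulli shift over an amenable group is Bernoulli \cite{OW}.

(3). Now $\Sigma$ is defined everywhere. For every $h\in\Zb\Gamma$, the map $\theta\mapsto\theta f^*$ sends $X_{hf}$ onto $X_h$, with kernel $X_f$ and equivariant section $\Sigma$. As in (1), $X_{hf}\cong X_f\times X_h$. For large $N$ we can choose $h\in\Zb\Gamma$ with $\|h-Nf^{-1}\|_1\le N/(4\|f\|_1)$. Then $\|hf-N\|_1\le N/4$, so $hf$ is lopsided and not exceptional. Apply Theorem~\ref{T-main}.
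\end{proof}

\end{document}
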